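# Only finitely many totally real fields admit a regular ternary quadratic lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many totally real number fields, of all degrees together, admit a positive definite spinor regular ternary quadratic lattice. The same therefore holds for regular lattices, which answers a question of Kala and Park. It also holds for universal lattices, which proves Kitaoka's conjecture for non-classical forms and for non-free lattices. The proof is unconditional.

## 1. Introduction

Let $K$ be a totally real number field with ring of integers $\mathcal O$. A *ternary lattice* is a finitely generated $\mathcal O$-module $L$ spanning a totally positive definite quadratic space $(V,Q)$ of dimension 3 over $K$. Write $Q(v)=B(v,v)$. The lattice $L$ is

- *regular* if it represents every element represented by its genus;
- *spinor regular* if it represents every element represented by its spinor genus;
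- *universal* if $Q(L\setminus\{0\})$ is the set of totally positive integers of $K$.

Universal lattices are regular, and regular lattices are spinor regular. We do not assume that $L$ is free, or that it is *classical*, meaning $B(L,L)\subset\mathcal O$.

### Previous results

Over $\mathbb Q$, Watson [W] proved that there are finitely many regular ternary lattices up to scaling. Earnest and Haensch [EH], building on Chan and Earnest [CE], completed the list of those that are spinor regular but not regular. Chan and Icaza [CI] proved that over each *fixed* $K$ there are finitely many regular ternary lattices up to isometry and scaling.

For varying $K$, Pfeuffer [Pf] proved that only finitely many fields admit a ternary lattice of class number one, and Kirschmer and Lorch [KL] listed these lattices. Kala and Park [KP, §1] record as open whether only finitely many fields admit a regular ternary lattice. Their own nonexistence results concern rank at least 4 over real quadratic fields.

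For universal lattices the question is Kitaoka's conjecture. Kala, Kominers, Oller and Yatsyna [KKOY] recently settled it for classical free lattices: the fields are exactly $\mathbb Q(\sqrt2)$, $\mathbb Q(\sqrt3)$ and $\mathbb Q(\sqrt5)$. They also treat classical non-free lattices when some totally positive unit is not a square, and they state that the non-classical case remains open. In that case finiteness was known in each fixed degree, by Kim, Kim and Park [KKP] in degree 2 and by Kala and Yatsyna [KY] in general. There are at most 13 quadratic fields with a universal ternary form [KKPYZ].

### New results

**Theorem.** *Only finitely many totally real number fields admit a spinor regular ternary lattice.*

**Corollary.** *Over all totally real number fields together, there are*

1. *only finitely many regular ternary lattices, up to isometry and scaling;*
2. *only finitely many universal ternary lattices, classical or not, up to isometry.*

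Part 1 follows from the Theorem and [CI]. For part 2, two universal lattices that differ by a scaling differ by a unit, and scaling by the square of a unit preserves the isometry class.

We do not determine the list of fields.

### Method

The key idea of [CE, EH] is that Watson transformations preserve spinor regularity and simplify a lattice at $\mathfrak p$ until it splits a hyperbolic plane. We use this descent to reach three explicit local shapes, uniformly in $K$ (§2).

In [EH] the descended lattice is compared with a table. Here we show instead that its dual must have a large theta series for *every* weighting of the real places (§3). In bounded degree, one well-chosen weighting contradicts this (§4). In large degree we average over the weightings (§7). The average is bounded using Zimmert's method for regulators (§5) and a count of lines of bounded height that is uniform in $K$ (§6).

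### Notation

The field $K$ has degree $d$, different $\mathfrak d$, discriminant $\Delta$ and regulator $R$. We embed $K$ in $\mathbb R^d$ by $\alpha\mapsto(\alpha_j)$. Operations on $\mathbb R^d$ are coordinatewise, with $\operatorname{Tr}x=\sum x_j$ and $Nx=\prod|x_j|$. At a prime $\mathfrak p$, we write $\varpi$ for a uniformizer and $q=N\mathfrak p$. The volume ideal of a lattice $\Lambda$ is $\mathfrak v\Lambda$, as in [OM]. For a lattice $\Lambda$ on $V$ and $y\in\mathbb R_{>0}^d$, put
$$\Theta_\Lambda(y)=\sum_{v\in\Lambda}e^{-\pi\operatorname{Tr}(yQ(v))}.$$
Implied constants depend only on the indicated parameters. In particular, they depend on $d$ only in §4.

## 2. Watson descent

We use the following necessary condition for spinor exceptions, due to Kneser [Kn]; see Schulze-Pillot [SP, Satz 2]. It is not needed for regular lattices.

**(K)** *Suppose $\alpha\ne0$ is represented by the genus of a ternary lattice $L$ but not by its spinor genus. Then for every prime $\mathfrak p$, all spinor norms of rotations of $L_\mathfrak p$ are norms from $K_\mathfrak p(\sqrt{-\alpha\det V})$.*

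Let $A(x,y)$ be the norm form of the ring of integers of the unramified quadratic extension of $K_\mathfrak p$.

**Proposition 1.** *Suppose $V$ carries a spinor regular ternary lattice. Then there are a lattice $M$ on $V$ and a fractional ideal $\mathfrak n$, with local generators $\nu=\nu_\mathfrak p$, such that the form $\nu^{-1}Q$ on each $M_\mathfrak p$ is equivalent to one of*
$$\text{(a) } xy+uz^2,\qquad \text{(b) } xy+u\varpi z^2,\qquad \text{(c) } \varpi A(x,y)+uz^2\qquad(u\in\mathcal O_\mathfrak p^\times).$$
*Let $\mathfrak E$ be the product of the primes of type (c). Then $M$ represents every totally positive $\alpha\in\mathfrak n$ that satisfies the following condition:*

- *if $\mathfrak E\neq\mathcal O$: $-\alpha\det V$ is a nonsquare at every $\mathfrak p\mid\mathfrak E$;*
- *if $\mathfrak E=\mathcal O$: $K(\sqrt{-\alpha\det V})/K$ ramifies at some finite prime.*

*Proof.* Let $L$ be spinor regular, and put
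$$\Lambda_\mathfrak p(k)=\{v\in L_\mathfrak p: Q(v)\in\mathfrak p^k\}.$$
As long as they are lattices, these sets are the iterated Watson transforms of $L_\mathfrak p$, in the form used in [CI, KP]. We choose an integer $k=k_\mathfrak p$ at each prime and put $\nu=\varpi^k$.

If $\mathfrak p$ is odd and $L_\mathfrak p$ is unimodular, take $k=0$. This gives type (a). Finitely many primes remain.

*Suppose $V_\mathfrak p$ is isotropic.* For small $k$ we have $\Lambda_\mathfrak p(k)=L_\mathfrak p$. For large $k$ the set $\Lambda_\mathfrak p(k)$ is not closed under addition, because $L_\mathfrak p$ contains two non-orthogonal isotropic vectors. Take the largest $k$ for which it is closed under addition. It is then a lattice.

By maximality it contains $e,e'$ with $Q(e),Q(e')\in\mathfrak p^{k+1}$ and $\operatorname{ord}2B(e,e')=k$. The bilinear form $2\nu^{-1}B$ is integral on $\Lambda_\mathfrak p(k)$ and unimodular on the span of $e,e'$. So this span splits off, and it is hyperbolic by Hensel's lemma. Thus $\nu^{-1}Q\cong xy+cz^2$ on $\Lambda_\mathfrak p(k)$, with $c\in\mathcal O_\mathfrak p$. This lattice represents all of $\mathfrak p^k$. The rotations $(x,y,z)\mapsto(ux,u^{-1}y,z)$ show that every unit is a spinor norm.

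*Suppose $V_\mathfrak p$ is anisotropic.* Take $k$ such that $\det(\nu^{-1}Q)$ has even valuation. An anisotropic ternary space over $K_\mathfrak p$ is determined by its determinant, so $\nu^{-1}Q$ has the form (c) in some basis of $V_\mathfrak p$. The value of (c) is integral exactly when $x,y,z$ are integral. Hence $\{v\in V_\mathfrak p:Q(v)\in\mathfrak p^k\}$ is a lattice of type (c).

Increasing $k$ by 2 multiplies this lattice by $\varpi$. So we may assume that it lies in $L_\mathfrak p$, and then it equals $\Lambda_\mathfrak p(k)$. It represents every $\alpha\in\mathfrak p^k$ for which $-\alpha\det V$ is a nonsquare. It is stable under all rotations of $V_\mathfrak p$, so its spinor norm group is $K_\mathfrak p^\times$ [OM, 91:6].

Now put $\mathfrak n=\prod\mathfrak p^{k_\mathfrak p}$ and $L'=\{v\in L:Q(v)\in\mathfrak n\}$. This is the lattice with localizations $\Lambda_\mathfrak p(k_\mathfrak p)$. Any lattice $L''$ in the spinor genus of $L'$ is contained in a lattice in the spinor genus of $L$: apply to $L$ the global and local isometries that carry $L'$ to $L''$. Hence $Q(L'')\subset Q(L)\cap\mathfrak n=Q(L')$, and $L'$ is spinor regular.

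An element $\alpha$ as in the statement is represented by the genus of $L'$. By (K) and the spinor norms found above, it is represented by the spinor genus of $L'$, and hence by $L'$.

Finally, enlarge $L'$ at the isotropic primes by rescaling the third basis vector until $c$ has valuation 0 or 1. This gives $M$. ∎

Fix $M$, $\mathfrak n$ and $\mathfrak E$ from now on. Let $\mathfrak D$ be the product of the primes of types (b) and (c). Put
$$S=\{w\in V:\operatorname{Tr}B(w,M)\subset\mathbb Z\},\qquad \mathfrak c=(\mathfrak n\mathfrak D\mathfrak d^2)^{-1}.$$

**Lemma 2.** *We have $\mathfrak vM=\frac14\mathfrak n^3\mathfrak D\mathfrak E$. Moreover $Q(S)\subset\mathfrak c$, $\mathfrak vS\subset4\mathfrak c^3$, and $\mathfrak v(S\cap P)\subset4\mathfrak c^2$ for every plane $P\subset V$.*

*Proof.* The first claim is read off from (a), (b) and (c).

The lattice $S$ is $\mathfrak d^{-1}$ times the $B$-dual of $M$. Invert the Gram matrices and divide $Q$ by a suitable generator of $\mathfrak c_\mathfrak p$. The form on $S_\mathfrak p$ becomes, respectively,
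$$4xy+u^{-1}z^2,\qquad 4\varpi xy+u^{-1}z^2,\qquad 4A^*(x,y)+\varpi u^{-1}z^2,$$
where $A^*$ has integral coefficients.

Each of these is four times an integral binary form plus $ez^2$ with $e$ integral. So it takes integral values, and its determinant lies in $4\mathcal O_\mathfrak p$. Two vectors with last coordinates $z,z'$ have values $ez^2,ez'^2$ modulo 4 and inner product $ezz'$ modulo 2. Their Gram determinant therefore lies in $4\mathcal O_\mathfrak p$. ∎

## 3. A lower bound for the dual theta series

Let $\omega$ be the number of primes of $K$ of norm at most 5.

**Lemma 3.** *There is a set $\mathcal G\subset\mathfrak n$ whose totally positive elements are all represented by $M$, and whose indicator function has the form*
$$1_{\mathcal G}=\sum_{i=1}^m\epsilon_i\,1_{\gamma_i+\mathfrak m_i\mathfrak n},\qquad\epsilon_i=\pm1,\quad\gamma_i\in\mathfrak n,\quad \mathfrak m_i\mid 30^4\mathfrak E.$$
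*Its density $\rho=\sum_i\epsilon_i/N\mathfrak m_i$ satisfies*
$$\rho\ge\tfrac12(N\mathfrak E)^{-1/2},\qquad \frac m\rho\le3\cdot2^d\Big(\frac{10}3\Big)^{\omega}N\mathfrak E,\qquad \frac1\rho\sum_i\frac1{N\mathfrak m_i}\le27^d.\tag{1}$$

*Proof.* Let $c=c_\mathfrak p$ represent the square class of $-\nu\det V$, with valuation 0 or 1. At finitely many primes we impose a condition $\alpha/\nu\in G_\mathfrak p\subset\mathcal O_\mathfrak p$. The set $G_\mathfrak p$ will have density $\rho_\mathfrak p$, and its indicator function will be a signed sum of $m_\mathfrak p$ indicator functions of residue classes. By the Chinese remainder theorem, $m=\prod m_\mathfrak p$ and $\rho=\prod\rho_\mathfrak p$.

*Case $\mathfrak E\ne\mathcal O$.* We impose conditions at the primes $\mathfrak p\mid\mathfrak E$, where $c$ is a unit. By Proposition 1 it suffices that $G_\mathfrak p$ avoids $\{cx^2:x\in\mathcal O_\mathfrak p\}$. We choose it as follows.

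| $q$ | $G_\mathfrak p$ | $m_\mathfrak p$ | $\rho_\mathfrak p$ | $m_\mathfrak p/(q\rho_\mathfrak p)$ |
|---|---|---|---|---|
| $2$ | complement of the four classes $cx^2+\mathfrak p^4$ | $5$ | $3/4$ | $10/3$ |
| $3$ | complement of $c+\mathfrak p$, $c\varpi^2+\mathfrak p^3$, $\mathfrak p^4$ | $4$ | $50/81$ | $54/25$ |
| $5$ | complement of $c+\mathfrak p$, $-c+\mathfrak p$, $\mathfrak p^2$ | $4$ | $14/25$ | $10/7$ |
| even, $\ge4$ | complement of the $q$ classes $cx^2+\mathfrak p^2$ | $q+1$ | $1-1/q$ | $\frac{q+1}{q-1}$ |
| odd, $\ge7$ | $c$ times the nonsquare units | $\frac{q-1}2$ | $\frac{q-1}{2q}$ | $1$ |

In the first row there are indeed four squares modulo $\mathfrak p^4$. They are $0,1,4,9$ if $K_\mathfrak p=\mathbb Q_2$, and the squares of $0,1,\varpi,1+\varpi$ otherwise. In the fourth row, $x^2$ modulo $\mathfrak p^2$ depends only on $x$ modulo $\mathfrak p$.

Every row has $\rho_\mathfrak p\ge q^{-1/2}$. The last column is at most $10/3$ for $q\le5$, and at most 2 at the remaining dyadic primes, of which there are at most $d$. This proves the first two bounds in (1).

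*Case $\mathfrak E=\mathcal O$.* We impose a condition at one dyadic prime $\mathfrak p$. If $c$ has valuation 1, take $G_\mathfrak p=\mathcal O_\mathfrak p\setminus\mathfrak p$. If $c$ is a unit, take $G_\mathfrak p$ as in the fourth row, now allowing $q=2$.

For $a\in G_\mathfrak p$, the element $ca$ either has valuation 1 or is a unit that is not a square modulo 4. So $K_\mathfrak p(\sqrt{ca})$ is ramified [OM, §63A], as Proposition 1 requires. Here $\rho\ge1/2$ and $m/\rho\le3q\le3\cdot2^d$.

In both cases, the last expression in (1) is a product of local factors. The factor is 1 if $q\geq 7$ is odd. Otherwise it is $(2-\rho_\mathfrak p)/\rho_\mathfrak p\le3$, and $\mathfrak p$ is one of the at most $3d$ primes dividing 30. ∎

Define
$$f(u)=(1+4u^2)^{-1/2}(1+4u^2/169)^{-1/2}.$$
Substituting $t=2u$ and using the symmetry $t\mapsto13/t$, we get
$$\int_{\mathbb R}f=2\int_0^{\sqrt{13}}\frac{dt}{\sqrt{(1+t^2)(1+t^2/169)}}\le2\log(\sqrt{13}+\sqrt{14})<4.\tag{2}$$

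For $y\in\mathbb R_{>0}^d$, define $\tau>0$ by $\tau^d=Ny/N\mathfrak c$. Put $\mathfrak a_i=(\mathfrak m_i\mathfrak n\mathfrak d)^{-1}$ and
$$E(y)=\frac1\rho\sum_{i=1}^m\frac1{N\mathfrak m_i}\sum_{0\ne\xi\in\mathfrak a_i}\prod_jf(\xi_j/y_j).$$
The inner sums converge, since $\prod_j(1+u_j^2)^{-1}$ is integrable and varies by a bounded factor on unit cubes. We record that
$$Z_i:=\frac{Ny}{N\mathfrak a_i}=\frac{\tau^dN\mathfrak m_i}{\Delta N\mathfrak D}\le\frac{30^{4d}\tau^d}{\Delta}.\tag{3}$$

**Proposition 4.** *For every $y\in\mathbb R_{>0}^d$,*
$$\Theta_S(y^{-1})\ge\frac12\Big(\frac{6\sqrt\tau}{13\pi}\Big)^d\big(1-E(y)\big).$$

*Proof.* We may assume $E(y)<1$. Let $\varphi(t)=e^{-\pi t}-e^{-13\pi t}$ for $t\ge0$, and $\varphi(t)=0$ for $t<0$. This function is continuous, and its Fourier transform satisfies
$$\hat\varphi(u)=\frac{12}{\pi(1+2iu)(13+2iu)},\qquad|\hat\varphi(u)|=\frac{12}{13\pi}f(u).$$
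Apply Poisson summation to each coset in Lemma 3. This is valid because the periodizations are continuous and have absolutely summable Fourier coefficients. We obtain
$$\Theta_M(y)\ge\sum_{\alpha\in\mathcal G}\prod_j\varphi(y_j\alpha_j)\ge\Big(\frac{12}{13\pi}\Big)^d\frac{\rho\,(1-E(y))}{Ny\,N\mathfrak n\,\sqrt\Delta}.$$

The covolume of $M$ for the inner product $\operatorname{Tr}B$ is $\Delta^{3/2}(N\mathfrak vM)^{1/2}$. So Poisson summation on $M$ and Lemma 2 give
$$\Theta_M(y)=\frac{2^d\,\Theta_S(y^{-1})}{(Ny\,N\mathfrak n\,\Delta)^{3/2}(N\mathfrak D\,N\mathfrak E)^{1/2}}.$$
Compare the two displays, using $\tau^d=Ny\,N\mathfrak n\,N\mathfrak D\,\Delta^2$ and $\rho\sqrt{N\mathfrak E}\ge\frac12$. ∎

## 4. Fields of a fixed degree

**Proposition 5.** *If $K$ admits a spinor regular ternary lattice, then $\Delta$ is bounded in terms of $d$.*

*Proof.* Let $\eta$ be a totally positive element of $(\mathfrak c\mathfrak d)^{-1}$ of least norm. The box $|x_j|<\eta_j$ contains no nonzero element $x$ of this ideal. Otherwise $\eta\pm x$ would be totally positive, with $N(\eta+x)N(\eta-x)<(N\eta)^2$. Minkowski's theorem therefore gives
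$$N\eta\,N\mathfrak c\le\Delta^{-1/2}.$$
(This is a case of a theorem of Chalk [Ch].) Choose $t\ge1$ with $N(t\eta)N\mathfrak c=\Delta^{-1/2}$, and put $y=(t\eta)^{-1}$. Then $\tau^d=\Delta^{1/2}$.

For $0\ne w\in S$, the number $\operatorname{Tr}(\eta Q(w))$ is a positive integer, by Lemma 2. So $S$ with the form $\operatorname{Tr}(y^{-1}Q)$ is a Euclidean lattice of rank $3d$ and minimum at least 1. By packing, $\Theta_S(y^{-1})\ll_d1$.

By (3), each nonzero point $u$ of the lattice $y^{-1}\mathfrak a_i\subset\mathbb R^d$ satisfies $Nu\ge Z_i^{-1}$. Hence
$$\|u\|_\infty\ge T:=30^{-4}\Delta^{1/(2d)}.$$
If $T\ge1$, the open unit cubes centred at these points are disjoint. So
$$\sum_{0\neq u\in y^{-1}\mathfrak a_i}\prod_j f(u_j)\ll_d\int_{\|u\|_\infty\ge T-1/2}\prod_j\frac{du_j}{1+u_j^2}\ll_d\frac1T.$$
The last bound in (1) now gives $E(y)\ll_d1/T$. Thus $E(y)\le\frac12$ once $\Delta$ is large in terms of $d$. Proposition 4 then yields $\Delta^{1/4}\ll_d\Theta_S(y^{-1})\ll_d1$. ∎

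It remains to bound $d$. From here on the numerical constants matter.

## 5. Averaging over the unit torus

The next lemma is Zimmert's regulator bound [Z, Satz 3], with the partial zeta function retained. We include a proof by his method.

**Lemma 6.** *For every $\sigma>1$ and every ideal class $\mathcal A$ of $K$,*
$$\zeta(\sigma,\mathcal A)\ll_\sigma R\,(2/7.1)^d.$$

*Proof.* Since $\zeta(\sigma,\mathcal A)$ decreases in $\sigma$, we may assume that $\sigma$ is close to 1.

Put $D=(\Delta/\pi^d)^{1/2}$. By Hecke's theorem, $D^s\Gamma(s/2)^d\zeta(s,\mathcal A)$ is invariant under $(s,\mathcal A)\mapsto(1-s,\mathcal A')$, where $\mathcal A\mathcal A'=[\mathfrak d]$. Its only poles are simple poles at 0 and 1, and the residue at 0 is $-2^{d-1}R$.

With $\psi=\Gamma'/\Gamma$, define
$$\log X=-d\,\psi(\sigma/2)-\frac2{\sigma-1}-1,\qquad F(s)=X^s\,\frac{\Gamma(s/2)^d}{\Gamma(\sigma-s/2)^d}\,\frac{s-1}{2\sigma-1-s}\,\zeta(s,\mathcal A).$$
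Both fractions in $F$ have modulus 1 on $\operatorname{Re}s=\sigma$. Therefore
$$|F(\sigma+it)|\le F(\sigma)=X^\sigma\zeta(\sigma,\mathcal A),\qquad\frac{F'(\sigma)}{F(\sigma)}=-1+\frac{\zeta'(\sigma,\mathcal A)}{\zeta(\sigma,\mathcal A)}\le-1.$$
In the strip $-1\le\operatorname{Re}s\le\sigma$, the only pole of $F$ is at 0. Away from that pole $F$ is bounded in the strip, by the functional equation, Stirling's formula and the Phragmén–Lindelöf principle. Put
$$J(c)=\frac1{2\pi i}\int_{\operatorname{Re}s=c}\frac{F(s)}{(s-\sigma)^2}\,ds.$$

Replacing $F(s)$ by $F(s)-F(\sigma)$ does not change $J(1/2)$. After this replacement, move the line to $\operatorname{Re}s=\sigma$, picking up half a residue:
$$J(1/2)=-\frac{F'(\sigma)}2+\frac1{2\pi}\int_{\mathbb R}\frac{F(\sigma)-\operatorname{Re}F(\sigma+it)}{t^2}\,dt\ge\frac{F(\sigma)}2.$$

We claim that $J(-1)\le0$. With $z=1-s$, the functional equation turns the integrand into $-X^{1-z}D^{2z-1}\zeta(z,\mathcal A')G(z)$, where
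$$G(z)=\left(\frac{\Gamma(\frac z2)}{\Gamma(\frac z2+\sigma-\frac12)}\right)^{d-1}\frac{\Gamma(\frac z2+1)}{\Gamma(\frac z2+\sigma+\frac12)}\Big(1+\frac1{z+2\sigma-2}\Big)\frac1{(z+\sigma-1)^2}.$$
Each factor is the Mellin transform of a positive measure on $(0,1]$. For the gamma quotients this is the beta integral. Also $G$ is integrable on $\operatorname{Re}z=2$. Hence
$$\frac1{2\pi i}\int_{\operatorname{Re}z=2}G(z)t^{-z}dz\ge0\qquad\text{for all }t>0.$$
Integrating the Dirichlet series term by term proves the claim.

Thus $J(1/2)$ is at most the residue of the integrand at 0, which is
$$\frac{2^{d-1}R}{\Gamma(\sigma)^d\sigma^2(2\sigma-1)}.$$
Combining the two bounds for $J(1/2)$ gives
$$\zeta(\sigma,\mathcal A)\ll_\sigma R\left(\frac{2e^{\sigma\psi(\sigma/2)}}{\Gamma(\sigma)}\right)^d.$$
As $\sigma\to1$ the base tends to $2/(4e^\gamma)$, where $\gamma$ is Euler's constant. Finally, $4e^\gamma=7.124\ldots>7.1$. ∎

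Let $\mathbb T$ be the quotient of $\{x\in\mathbb R_{>0}^d:Nx=1\}$ by the vectors $(|\varepsilon_j|)_j$ with $\varepsilon\in\mathcal O^\times$. It is a compact torus, and we give it the Haar probability measure. For a function $h$ on $\mathbb R$, put $\mu_h(s)=\int_{\mathbb R}h(u)|u|^{s-1}du$.

**Lemma 7.** *Let $h\ge0$ be even and nonincreasing on $[0,\infty)$. For every fractional ideal $\mathfrak a$, every $r\in\mathbb R_{>0}^d$ and every $s>1$,*
$$\int_{\mathbb T}\sum_{0\ne\xi\in\mathfrak a}\prod_jh(r_jx_j\xi_j)\,dx\ll_s\Big(\frac{\mu_h(s)}{7.1}\Big)^d(Nr\,N\mathfrak a)^{-s}.$$

*Proof.* Unfolding the sum over units, the left side equals $\frac2R\sum_{(\xi)\subset\mathfrak a}\Phi(Nr\,N\xi)$. Here the sum runs over nonzero principal ideals, and
$$\Phi(Y)=\int_{u_j>0,\ u_1\cdots u_d=Y}\prod_{j=1}^dh(u_j)\,\frac{du_1}{u_1}\cdots\frac{du_{d-1}}{u_{d-1}}.$$
By monotonicity, $h(u)u^s\le s\mu_h(s)/2$ for $u>0$. Multiply the integrand by $\prod u_j^s=Y^s$, apply this bound to $u_d$, and integrate over the other variables. This gives
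$$\Phi(Y)\le s\,(\mu_h(s)/2)^d\,Y^{-s}.$$
Since $\sum_{(\xi)\subset\mathfrak a}(N\xi)^{-s}=(N\mathfrak a)^{-s}\zeta(s,[\mathfrak a^{-1}])$, Lemma 6 finishes the proof. ∎

## 6. Counting lines uniformly in the field

Bounds for points of bounded height that are uniform in the field go back to Loher and Masser [LM]. We need particular exponential constants, which we obtain from the fact that all places are real.

Let $\Lambda$ be an $\mathcal O$-lattice on a $K$-vector space $W$. A *metric* $g=(g_j)$ is a choice of inner product on each of the $d$ real completions of $W$. For a $K$-subspace $U$, write $\Lambda\cap U=\mathfrak b_1w_1\oplus\dots\oplus\mathfrak b_kw_k$ and define its height by
$$H(U)=N(\mathfrak b_1\cdots\mathfrak b_k)^2\prod_j\det\big(g_j(w_a,w_b)\big)_{a,b}.$$

We use two standard facts. First, let $\ell\ne\ell'$ be lines making an angle $\theta_j$ at the $j$-th place. Since $\Lambda\cap(\ell+\ell')$ contains $(\Lambda\cap\ell)+(\Lambda\cap\ell')$,
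$$H(\ell+\ell')\le H(\ell)H(\ell')\prod_j\sin^2\theta_j.\tag{4}$$
Second, give $W/\ell$ the image of $\Lambda$ and the quotient metric. Then $H(U/\ell)=H(U)/H(\ell)$ for all $U\supset\ell$.

Fix $1<\lambda<2$.

**Lemma 8.** *If $\dim W=2$, the number of lines of height at most $X$ is*
$$\ll_\lambda d^3\left(1+\Big(\frac X{2^d\sqrt{H(W)}}\Big)^\lambda\right).$$

*Proof.* Put $T=2^d\sqrt{H(W)}/(d+1)$. We first show that at most $d$ lines have height less than $T$.

For $n$ lines in a Euclidean plane with directions $\phi_a$, Hadamard's inequality for the Vandermonde determinant gives
$$\prod_{a<b}4\sin^2(\phi_a-\phi_b)=\prod_{a<b}|e^{2i\phi_a}-e^{2i\phi_b}|^2\le n^n.$$
Take $n=d+1$ distinct lines of $W$ and multiply (4) over all pairs. Taking the $n(n-1)$-th root gives $\sqrt{H(W)}\le(d+1)2^{-d}\max_aH(\ell_a)$, as required.

Now fix a finite set $\mathcal L$ of lines. Let $g$ range over all metrics with the given value of $H(W)$. The bound just proved holds for each of them. Put
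$$\Sigma=\sup_g\sum_{\ell\in\mathcal L,\ H_g(\ell)\ge T}H_g(\ell)^{-\lambda}<\infty.$$

Given $g$, choose a uniformly random orthonormal frame for $g_1$. In this frame replace $x^2+y^2$ by $2x^2+y^2/2$, and call the new metric $g'$. This does not change $H(W)$. It multiplies the height of each line by
$$\kappa=2\cos^2\phi+\tfrac12\sin^2\phi\ge\tfrac12,$$
where $\phi$ is uniformly distributed. The mean of $\kappa^{-1}$ is 1. By strict convexity, the mean of $\kappa^{-\lambda}$ is $1+c$ for some $c=c(\lambda)>0$. So some choice of $g'$ satisfies
$$(1+c)\sum_{\ell\in\mathcal L,\ H_g(\ell)\ge T}H_g(\ell)^{-\lambda}\le\sum_{\ell\in\mathcal L,\ H_g(\ell)\ge T}H_{g'}(\ell)^{-\lambda}\le\Sigma+d\,(T/2)^{-\lambda}.$$
The last term accounts for the at most $d$ lines whose new height lies in $[T/2,T)$.

Taking the supremum over $g$ gives $\Sigma\le c^{-1}d(2/T)^\lambda$. Hence at most $d+c^{-1}d(2X/T)^\lambda$ lines of $\mathcal L$ have height at most $X$. This bound does not depend on $\mathcal L$. ∎

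Now let $\dim W=3$, and put $\beta=0.55$. Call two lines *close* if $\prod_j\sin^2\theta_j\le\beta^d$.

**Lemma 9.** *There is an absolute constant $n_0$ such that among any $n_0$ lines of $W$, two are close.*

*Proof.* Let $u_1,\dots,u_n$ be unit vectors in $\mathbb R^3$. We use the Sidelnikov–Welch inequality
$$\sum_{a,b}\langle u_a,u_b\rangle^{2k}\ge\frac{n^2}{2k+1}.$$
To prove it, let $\Omega$ be the mean of $u^{\otimes2k}$ over the unit sphere. Then $\langle\Omega,u^{\otimes2k}\rangle=\|\Omega\|^2=1/(2k+1)$ for every unit vector $u$. Now apply Cauchy–Schwarz to $\Omega$ and $\sum_au_a^{\otimes2k}$.

So the mean of $\langle u_a,u_b\rangle^{2k}$ over $a\ne b$ is at least $\frac1{2k+1}-\frac1{n-1}$. For every $k_0$ we have $\log\sin^2\theta\le-\sum_{k\le k_0}k^{-1}\cos^{2k}\theta$. Hence the mean of $\log\sin^2\theta$ over the pairs is at most
$$-\sum_{k\le k_0}\frac1k\Big(\frac1{2k+1}-\frac1{n-1}\Big).$$
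Now
$$\sum_{k\ge1}\frac1{k(2k+1)}=2-2\log2>0.61,\qquad-\log\beta<0.60.$$
So we can fix $k_0$, and then $n=n_0$, such that this mean is at most $\log\beta$. Summing over the $d$ places shows that some pair is close. ∎

**Proposition 10.** *Suppose $\dim W=3$, $H(W)\ge4^d$, and $H(P)\ge4^d$ for all planes $P$. Then the number of lines of height at most $X$ is*
$$\ll_\lambda d^6\Big(1+\big(4^{-d}X\big)^\lambda+\big((\beta/4)^dX^{3/2}\big)^\lambda\Big).$$

*Proof.* Among these lines choose a maximal family in which no two are close. It has fewer than $n_0$ members, and every other line of height at most $X$ is close to one of them. So it suffices to count the lines $\ell\neq\ell_0$ of height at most $X$ that are close to a fixed line $\ell_0$ of height $H_0\le X$.

By (4), such a line lies in a plane $P\supset\ell_0$ with
$$4^d\le H(P)\le h_1:=\beta^dH_0X.$$
Put $h_0=4^d\sqrt{H_0}$. By Lemma 8 applied to $W/\ell_0$, the number of planes $P\supset\ell_0$ with $H(P)\le h$ is $\ll_\lambda d^3(1+(h/h_0)^\lambda)$. Summing over dyadic ranges between $4^d$ and $h_1$, we find that the planes in question satisfy
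$$\sum_P1\ll_\lambda d^3\big(1+(h_1/h_0)^\lambda\big),\qquad\sum_PH(P)^{-\lambda/2}\ll_\lambda d^3\big(2^{-d\lambda}+(\sqrt{h_1}/h_0)^\lambda\big).$$

Now apply Lemma 8 inside each $P$. The number of lines is
$$\ll_\lambda d^6\left(1+\Big(\frac{h_1}{h_0}\Big)^\lambda+\Big(\frac X{4^d}\Big)^\lambda+\Big(\frac{X\sqrt{h_1}}{2^dh_0}\Big)^\lambda\right).$$
Finally,
$$\frac{h_1}{h_0}\le(\beta/4)^dX^{3/2},\qquad\frac{X\sqrt{h_1}}{2^dh_0}=(\sqrt\beta/8)^dX^{3/2}\le(\beta/4)^dX^{3/2}.\qquad∎$$

## 7. Fields of large degree

We need the unconditional Odlyzko–Poitou discriminant bound, including its prime terms [Od, §2]. Apply the explicit formula to the test function $e^{-\epsilon x^2}/\cosh(x/2)$, for which the zeros contribute nonnegatively. For every totally real field this gives
$$\log\Delta\ge d\log A_\epsilon-C_\epsilon+4\sum_{\mathfrak p}\sum_{k\ge1}\frac{\log q}{q^k+1}\,e^{-\epsilon(k\log q)^2}.$$
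Here $A_\epsilon$ and $C_\epsilon$ depend only on $\epsilon>0$, and $A_\epsilon\to4\pi e^{1+\gamma}=60.8\ldots$ as $\epsilon\to0$. For $2\le q\le5$,
$$4\log q\,\Big(\frac1{q+1}+\frac1{q^2+1}\Big)>\frac{4\log q}q>\log\frac{10}3.$$
Fixing a small $\epsilon$, we conclude that for all sufficiently large $d$,
$$\Delta\ge60^d\,(10/3)^\omega.\tag{5}$$

**Proposition 11.** *If $K$ admits a spinor regular ternary lattice, then $d$ is bounded by an absolute constant.*

*Proof.* Assume that $d$ is large enough for (5). For $x\in\mathbb R_{>0}^d$ with $Nx=1$, put
$$y=47\,(N\mathfrak c)^{1/d}\,x^{-2},$$
so that $\tau=47$. Both $E(y)$ and $\Theta_S(y^{-1})$ are functions of $x\in\mathbb T$. We estimate the mean of $\Theta_S(y^{-1})$ in two ways.

*Lower bound.* By (2) we can fix an absolute $\sigma>1$ with $\mu_f(\sigma)30^{4(\sigma-1)}\le4$. By (3) and (5) we have $Z_i\le30^{4d}$, and so $Z_i^\sigma\le30^{4d(\sigma-1)}Z_i$.

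The map $x\mapsto x^2$ preserves Haar measure on $\mathbb T$. Hence Lemma 7, followed by (3), (1) and (5), gives
$$\int_{\mathbb T}E(y)\,dx\ll\frac1\rho\Big(\frac4{7.1}\Big)^d\sum_i\frac{Z_i}{N\mathfrak m_i}=\Big(\frac{4\cdot47}{7.1}\Big)^d\frac m{\rho\,\Delta N\mathfrak D}\le3\Big(\frac{376}{426}\Big)^d.$$
This tends to 0 as $d\to\infty$. Since $6\sqrt{47}/(13\pi)>1.007$, Proposition 4 shows that for large $d$,
$$\int_{\mathbb T}\Theta_S(y^{-1})\,dx\ge\tfrac14\,(1.007)^d.\tag{6}$$

*Upper bound.* Give $S$ the metric in which $g_j$ is $(N\mathfrak c)^{-1/d}$ times the $j$-th conjugate of $B$. Then $H(U)=N\mathfrak v(S\cap U)/(N\mathfrak c)^{\dim U}$. By Lemma 2, every line has height at least 1, and the hypotheses of Proposition 10 hold.

Group the nonzero vectors of $S$ by the line they span:
$$\int_{\mathbb T}\Theta_S(y^{-1})\,dx=1+\sum_\ell I(\ell).$$
If $S\cap\ell=\mathfrak aw$, then $I(\ell)$ is the integral of Lemma 7 with $h(u)=e^{-\pi u^2}$ and $r_j=(g_j(w,w)/47)^{1/2}$. In that case $Nr\,N\mathfrak a=(H(\ell)/47^d)^{1/2}$ and $\mu_h(s)=\pi^{-s/2}\Gamma(s/2)$. So for every $s>1$,
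$$I(\ell)\ll_sa(s)^dH(\ell)^{-s/2},\qquad a(s)=\frac{(47/\pi)^{s/2}\,\Gamma(s/2)}{7.1}.\tag{7}$$

For $X=2,4,8,\dots$, count the lines with $X/2\le H(\ell)<X$ by Proposition 10. Against the three terms of that bound, use (7) with $s=\lambda^2$, $2\lambda^2$ and $3\lambda^2$, respectively. The resulting exponents of $X$ are
$$-\tfrac12\lambda^2,\qquad\lambda-\lambda^2,\qquad\tfrac32(\lambda-\lambda^2).$$
All are negative, so the sum over $X$ converges and
$$\sum_\ell I(\ell)\ll_\lambda d^6\Big(a(\lambda^2)^d+\big(4^{-\lambda}a(2\lambda^2)\big)^d+\big((\beta/4)^\lambda a(3\lambda^2)\big)^d\Big).$$
As $\lambda\to1$, the three bases tend to
$$\frac{\sqrt{47}}{7.1}<0.966,\qquad\frac{47}{28.4\,\pi}<0.527,\qquad\frac{0.1375\cdot47^{3/2}}{14.2\,\pi}<0.994.$$
Fix an absolute $\lambda>1$ for which all three bases are less than $0.995$. Then
$$\int_{\mathbb T}\Theta_S(y^{-1})\,dx\le1+O\big(d^6(0.995)^d\big),$$
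with an absolute implied constant. For large $d$ this contradicts (6). ∎

**Proof of the Theorem.** Proposition 11 bounds the degree of $K$, and Proposition 5 then bounds its discriminant. By Hermite's theorem only finitely many fields remain. ∎

## References

[Ch] J. H. H. Chalk, *On the positive values of linear forms*, Quart. J. Math. 18 (1947).

[CE] W. K. Chan, A. G. Earnest, *Discriminant bounds for spinor regular ternary quadratic lattices*, J. London Math. Soc. 69 (2004), 545–561.

[CI] W. K. Chan, M. I. Icaza, *Positive definite almost regular ternary quadratic forms over totally real number fields*, Bull. London Math. Soc. 40 (2008).

[EH] A. G. Earnest, A. Haensch, *Completeness of the list of spinor regular ternary quadratic forms*, arXiv:1711.05811.

[KKOY] V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, *Kitaoka's Conjecture on universal quadratic forms is true*, arXiv:2611.37744.

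[KKPYZ] V. Kala, J. Krásenský, D. Park, P. Yatsyna, B. Żmija, *Kitaoka's conjecture for quadratic fields*, arXiv:2501.19371.

[KP] V. Kala, D. Park, *Regular quadratic lattices are rare over real quadratic fields*, arXiv:2611.27574.

[KY] V. Kala, P. Yatsyna, *On Kitaoka's conjecture and lifting problem for universal quadratic forms*, Bull. London Math. Soc. 55 (2023).

[KKP] B. M. Kim, M.-H. Kim, D. Park, *Real quadratic fields admitting universal lattices of rank 7*, J. Number Theory 233 (2022), 456–466.

[KL] M. Kirschmer, D. Lorch, *Ternary quadratic forms over number fields with small class number*, J. Number Theory 161 (2016).

[Kn] M. Kneser, *Darstellungsmaße indefiniter quadratischer Formen*, Math. Z. 77 (1961).

[LM] T. Loher, D. Masser, *Uniformly counting points of bounded height*, Acta Arith. 113 (2004).

[Od] A. M. Odlyzko, *Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results*, Sém. Théor. Nombres Bordeaux 2 (1990), 119–141.

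[OM] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.

[Pf] H. Pfeuffer, *Einklassige Geschlechter totalpositiver quadratischer Formen in totalreellen algebraischen Zahlkörpern*, J. Number Theory 3 (1971).

[SP] R. Schulze-Pillot, *Darstellung durch Spinorgeschlechter ternärer quadratischer Formen*, J. Number Theory 12 (1980).

[W] G. L. Watson, *Some problems in the theory of numbers*, Ph.D. thesis, University of London, 1953.

[Z] R. Zimmert, *Ideale kleiner Norm in Idealklassen und eine Regulatorabschätzung*, Invent. Math. 62 (1981).
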